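\documentclass[11pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fD}{\mathfrak D}
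\newcommand{\fE}{\mathfrak E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\sE}{\mathsf E}
\newcommand{\sV}{\mathsf V}
\newcommand{\sg}{\mathsf g}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{Stochastic Burgers limits of open quantum spin chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the KPZ equation from an interacting quantum many-body system. Particles on a
chain move coherently, under an arbitrary translation invariant, finite range, number
conserving Hamiltonian of fixed strength, and they also hop incoherently with a weak bias.
We prove that the multi-time correlation functions of the density converge to those of the
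derivative of the Hopf--Cole solution of the KPZ equation, with a viscosity that depends on
the Hamiltonian. We also treat chains with several conserved charges, which need not commute
and need not travel at the same velocity. There the limit is a family of independent coupled
stochastic Burgers equations, one for each velocity. For $SU(d)$ symmetry we obtain a
matrix-valued stochastic Burgers equation. Neither integrability nor a gradient condition is
assumed.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The coherent asymmetric exclusion process, which goes back to \cite{TWV}, is a Markovian
evolution of a chain of two-level quantum systems. Each site is empty or occupied. We denote
by $\sigma^\pm$ the matrices that add and remove a particle, we set $\eta=\sigma^+\sigma^-$,
and we write $\alpha[x]$ for a matrix $\alpha$ acting at the site $x$. With
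$\cD[K]X:=K^*XK-\frac12(K^*KX+XK^*K)$, observables evolve under the Lindblad generator
\begin{equation}\label{eq:ASEP}
L=i[H,\cdot\,]+\sum_x\Big((1+\gamma\eps)\,\cD\big[\sigma^-[x]\sigma^+[x+1]\big]
+\cD\big[\sigma^+[x]\sigma^-[x+1]\big]+\nu\,\cD\big[\eta[x]\big]\Big).
\end{equation}
Here $\gamma\eps>0$ is the bias and $\nu\ge0$ is an optional dephasing rate. The Hamiltonian
$H$ is the sum of the translates of a local Hermitian operator $h$ that commutes with the
particle number. The standard example is the XXZ chain,
$h=J_0(\sigma^+[0]\sigma^-[1]+\sigma^-[0]\sigma^+[1])+\Delta\,\eta[0]\eta[1]$. When $H=0$,
functions of the occupation numbers evolve as in the classical asymmetric simple exclusion
process (ASEP). In general they do not form a closed system, because the Hamiltonian creates
coherences, and these carry a part of the current.

The weak universality conjecture says that a weakly driven one-dimensional system with a
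conserved density is described by the KPZ equation, or equivalently by the stochastic Burgers
equation. With several conserved densities one expects the coupled equations of nonlinear
fluctuating hydrodynamics \cite{Sp}. We prove these predictions in equilibrium, for
\eqref{eq:ASEP} and for a class of chains with several charges, possibly non-commuting.

We first describe earlier work. For the classical ASEP the conjecture was proved by Bertini
and Giacomin \cite{BG}, using the microscopic Hopf--Cole transform of G\"artner \cite{Ga}.
An approximate version of the transform was used in \cite{DT} for certain longer range jumps.
Gon\c calves and Jara \cite{GJ} introduced a second order Boltzmann--Gibbs principle, which,
together with the uniqueness theorem of \cite{GP18}, covers stationary exclusion processes
satisfying the gradient condition. Coupled equations were derived in \cite{BFS} from
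multi-species zero range processes whose characteristic velocities all coincide. A particular
model with two different velocities was treated in \cite{CGMO}. Both of these are gradient
systems.

On the quantum side, Jin, Krajenbrink and Bernard \cite{JKB} found a Hopf--Cole transform
for a chain driven by quantum noise. In their model the averaged dynamics of the occupation
numbers is the classical ASEP. For \eqref{eq:ASEP} with the XXZ Hamiltonian, Liu, Li, Lu, Xu
and Pan \cite{Liu} recently gave numerical evidence of KPZ behaviour. In particular they
tested the crossover at length $\eps^{-2}$ and time $\eps^{-4}$, which is the regime of this
paper. Superdiffusion in coherent asymmetric exclusion is the subject of the preprint
\cite{Sup}, and bounds on diffusion in open spin chains are proved in \cite{AD}. To our
knowledge, convergence to the KPZ equation has not been proved for any chain in which the
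coherences act back on the density.

\subsection{Main results}

Throughout, $n\to\infty$ is an integer and $\eps=n^{-1/2}$. The chain lives on a ring
$\Z/N\Z$, where $N=N(n)\ge n^2$ is arbitrary. Since $N$ may grow as fast as we please, the
results also hold for the infinite chain constructed in \cite{NVZ}. We write
$P^n_t:=e^{n^2tL}$.

\subsubsection{One conserved charge}

Fix $\rho\in(0,1)$. The diagonal product state $\omega$ of density $\rho$ is stationary for
\eqref{eq:ASEP}. For $\phi\in C_c^\infty(\R)$, the fluctuation field in the moving frame is
\[
Y^n_t(\phi):=\frac1{\sqrt n}\sum_x\phi\Big(\frac xn-\gamma(1-2\rho)\sqrt n\,t\Big)
\frac{\eta[x]-\rho}{\sqrt{\rho(1-\rho)}} .
\]
A quantum evolution has no trajectories, so the role of finite-dimensional distributions is
played by time-ordered correlation functions. Given $0\le t_1\le\dots\le t_k$ and test
functions $\phi_j,\psi_j$, put $W_j=e^{iY^n_{t_j}(\phi_j)}$, $W_j'=e^{iY^n_{t_j}(\psi_j)}$ and
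\begin{equation}\label{eq:corr}
\mathsf C_n:=\omega\Big(W_1\,P^n_{t_2-t_1}\big(W_2\cdots
P^n_{t_k-t_{k-1}}(W_kW_k')\cdots W_2'\big)\,W_1'\Big).
\end{equation}
We say that $Y^n$ \emph{converges} to a distribution-valued process $Y$ if, for all such data,
\begin{equation}\label{eq:conv}
\mathsf C_n\to\EE\exp\Big(i\sum_{j=1}^kY_{t_j}(\phi_j+\psi_j)\Big),\qquad
\omega\big(Y^n_0(\phi)\,P^n_tY^n_t(\psi)\big)\to\EE\big[Y_0(\phi)Y_t(\psi)\big].
\end{equation}

\begin{thm}\label{thm:one}
For every $h$, $\nu$ and $\rho$ there is a constant $D\ge1$ such that, for every $\gamma>0$,
the field $Y^n$ converges to the stationary Hopf--Cole solution of
\begin{equation}\label{eq:SBE}
\partial_tY=D\,\partial_x^2Y+\lambda\,\partial_x(Y^2)+\sqrt{2D}\,\partial_x\xi,
\qquad \lambda=\gamma\sqrt{\rho(1-\rho)},
\end{equation}
where $\xi$ is space-time white noise. That is, $Y=\frac D\lambda\partial_x\log Z$, where
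$\partial_tZ=D\partial_x^2Z+\lambda\sqrt{2/D}\,Z\xi$ and $\frac D\lambda\log Z_0$ is a standard
two-sided Brownian motion. For the XXZ chain with $J_0\ne0$ one has $D>1$.
\end{thm}

Without a Hamiltonian $D=1$, so the coherent motion is visible in the limit.

\begin{rem}
The functions \eqref{eq:corr} determine the statistics of repeated measurements. Measuring a
Hermitian operator $Y$ with precision $\varsigma>0$ is described by the Kraus operators
$A_y=(2\pi\varsigma^2)^{-1/4}e^{-(Y-y)^2/4\varsigma^2}$. With $z$ a centered Gaussian of variance
$1/4\varsigma^2$,
\[
\int e^{i\theta y}A_yXA_y\,dy=e^{-\varsigma^2\theta^2/2}\,
\EE\big[e^{i(\theta/2+z)Y}Xe^{i(\theta/2-z)Y}\big].
\]
Thus \eqref{eq:conv} implies that the outcomes of successive measurements of
$Y^n_{t_j}(\phi_j)$, with their back-action taken into account, converge jointly in law to
the variables $Y_{t_j}(\phi_j)$ plus independent Gaussian errors of variance $\varsigma^2$.
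\end{rem}

\subsubsection{Several conserved charges}

Let each site carry the space $\C^d=\bigoplus_i\C^{d_i}$, with $d\ge2$, and let $\pi_i$ be the
projections onto the summands. The charges are the elements of the algebra
$\fB:=\bigoplus_i\pi_iM_d(\C)\pi_i$. One may think of $i$ as a species with $d_i$ internal
states. Charges fail to commute as soon as some $d_i>1$. An operator on a finite set $I$ of
sites is \emph{invariant} if it commutes with $\sum_{x\in I}\alpha[x]$ for all $\alpha\in\fB$.
Equivalently, it commutes with $e^{\otimes I}$ for all $e\in\fB$.

Fix $\Lambda=\{0,\dots,r\}$ with $r\ge1$, and finitely many invariant operators $h,V_k,K_k$ on
$\Lambda$, with $h$ and $V_k$ Hermitian. Let $\tau$ be the shift by one site to the right. Set
\begin{equation}\label{eq:gen}
\ell:=i[h,\cdot\,]+\sum_k\cD[V_k],\qquad a:=\sum_k\cD[K_k],\qquad
L:=\sum_x(\ell_x+\eps a_x),
\end{equation}
where $\ell_x,a_x$ are the translates acting on $\Lambda+x$.

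\begin{assumption}\label{ass}
\leavevmode
\begin{enumerate}[(1)]
\item The unital algebra generated by the $V_k$ contains the transposition $T_{01}$ of the
sites $0$ and $1$, and all differences $\pi_i[0]-\pi_i[1]$. If two or more of the $d_i$ exceed
$1$, it also contains all $\pi_i[0]$.
\item $\sum_k[K_k,K_k^*]=G-\tau G$ for an invariant Hermitian operator $G$ on $\{0,\dots,r-1\}$.
\end{enumerate}
\end{assumption}

The first condition says that the noise mixes neighbouring sites. The second makes the
following product states stationary. Fix a density matrix $\varrho=\sum_ip_i\pi_i$ with all
$p_i>0$, and let $\omega$ be the product state with one-site density matrix $\varrho$. Let
$\fq$ be the real space of Hermitian $\alpha\in\fB$ with $\omega(\alpha)=0$, with the scalar
product $\ip\alpha\beta=\omega(\alpha\beta)$. The mean current $J:\fq\to\fq$ and its Taylor
coefficients are defined by
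\begin{equation}\label{eq:flux}
\begin{gathered}
\ip\alpha{J(\beta)}:=\tr\Big[\big(\varrho(1+\beta)\big)^{\otimes\Lambda}\,
a\Big(\sum_{x\in\Lambda}x\,\alpha[x]\Big)\Big],\\
J(\beta)=J(0)+\sV\beta+\Gamma(\beta,\beta)+O(|\beta|^3).
\end{gathered}
\end{equation}
We also regard the symmetric bilinear map $\Gamma$ as a linear map $\fq\otimes\fq\to\fq$.

\begin{lemma}\label{lem:flux}
The matrix $\sV$ is symmetric. On each eigenspace $\fq_v=\ker(\sV-v)$, the form
$\ip{\alpha_1}{\Gamma(\alpha_2,\alpha_3)}$ is symmetric in its three arguments.
\end{lemma}

The eigenvalues $v$ are the characteristic velocities. Let $\Pi_v$ be the orthogonal
projection onto $\fq_v$. We observe each mode in its own frame: for
$\phi\in C_c^\infty(\R;\fq)$,
\[
\phi^t(y):=\sum_v\Pi_v\phi(y-v\sqrt n\,t),\qquad
Y^n_t(\phi):=\frac1{\sqrt n}\sum_x\phi^t(x/n)[x].
\]
Given a matrix $D$ on $\fq$ with positive definite symmetric part, put
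$\bar D=\sum_v\Pi_vD\Pi_v$ and $\bar\Gamma=\sum_v\Pi_v\Gamma(\Pi_v\cdot,\Pi_v\cdot)$. The
limiting equation, driven by a $\fq$-valued space-time white noise $\xi$, is
\begin{equation}\label{eq:CSBE}
\partial_tY=\bar D\,\partial_x^2Y-\partial_x\bar\Gamma(Y,Y)
+(\bar D+\bar D^{\mathsf T})^{1/2}\partial_x\xi .
\end{equation}
As in \cite{GP20,GPP}, we give it a meaning through its generator.

Let $\cF$ be the $L^2$ space of $\fq$-valued white noise $Y$ on $\R$, and let
$\sE_\phi:=e^{Y(\phi)-\|\phi\|^2/2}$. We write $\fD_x$ for the Malliavin derivative and put
$\fE(u):=\int\EE|\partial_x\fD_xu|^2dx$, computed chaos by chaos. For $u\in\cF$, the $k$-th
derivative of $\phi\mapsto\ip{\sE_\phi}u$ is given by the kernel
$u^{(k)}_\phi=\EE[\sE_\phi\,\fD^ku]\in L^2(\R^k;\fq^{\otimes k})$. The chaos components of
$\sE_\phi$ decay faster than exponentially. Hence
$\|u^{(2)}_\phi\|^2_{H^1(\R^2)}\le C_\phi(\|u\|^2+\fE(u))$, and $u^{(2)}_\phi$ has a trace on the
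diagonal whenever $\fE(u)<\infty$. For such $u$ we set
\begin{equation}\label{eq:limitgen}
\ip{\sE_\phi}{\mathcal Lu}:=\int\ip{\bar D\phi''-\bar\Gamma(\phi,\phi)'}{u^{(1)}_\phi}\,dx
-\int\ip{\phi'(x)}{\bar\Gamma u^{(2)}_\phi(x,x)}\,dx .
\end{equation}
On cylinder functions this is the generator of \eqref{eq:CSBE}, by It\^o's formula and Gaussian
integration by parts.

\begin{defn}\label{def:K}
A \emph{solution of the Kolmogorov equation} with initial value $f\in\cF$ is a locally bounded
measurable map $t\mapsto u_t\in\cF$ such that, for all $t\ge0$ and $\phi\in C_c^\infty(\R;\fq)$,
\begin{equation}\label{eq:K}
\int_0^t\fE(u_s)\,ds<\infty,\qquad
\ip{\sE_\phi}{u_t}=\ip{\sE_\phi}f+\int_0^t\ip{\sE_\phi}{\mathcal Lu_s}\,ds .
\end{equation}
\end{defn}

\begin{thm}\label{thm:many}
Under Assumption~\ref{ass} there is a real matrix $D$ with positive definite symmetric part,
depending on $\ell$ and $\varrho$ but not on $a$, with the following properties.
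\begin{enumerate}[(1)]
\item For each $f\in\cF$ the Kolmogorov equation has a unique solution $\cP_tf$. The operators
$\cP_t$ form a Markov semigroup preserving white noise. For the associated stationary process
$Y$, which we call the stationary solution of \eqref{eq:CSBE}, the components $\Pi_vY$ are
independent.
\item The field $Y^n$ converges to $Y$ in the sense of \eqref{eq:conv}.
\end{enumerate}
\end{thm}

The matrix $D$ is given by the cell problem \eqref{eq:D}, a form of the Green--Kubo formula.
In the next example the charges do not commute.

\begin{cor}\label{cor:SU}
Let $\fB=M_d(\C)$ and $V_1=T_{01}$, and let $h$ be any $SU(d)$-invariant interaction. There is
an invariant operator $K$ on three sites with $[K,K^*]=T_{12}-T_{01}$. For $a=\cD[K]$, the field
$Y^n$ converges to the stationary solution, with values in traceless Hermitian matrices, of
\[
\partial_tY=D\,\partial_x^2Y-\frac2d\,\partial_x\Big(Y^2-\frac1d\tr Y^2\Big)
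+\sqrt{2D}\,\partial_x\xi ,
\]
where $D>0$ is a scalar. The nonlinearity is nonzero exactly when $d\ge3$.
\end{cor}

Let us explain the proof. We apply the adjoint generator to products
$\bigotimes_x(1+\eps\phi(x/n))$, which are non-commutative versions of G\"artner's transform.
They satisfy no closed equation. However, after a small correction they satisfy the discrete
analogue of \eqref{eq:limitgen}, up to an error controlled by the Dirichlet form. The
correction comes from the non-gradient method of Varadhan and Quastel \cite{Va,Qu}, in the
form with a sector condition used in \cite{Ko}. It follows that every weak limit of the
Heisenberg evolution solves the Kolmogorov equation, whose solution is unique. The same
argument for the adjoint dynamics upgrades weak convergence to strong convergence, and strong
convergence can be iterated inside \eqref{eq:corr}. No path space is needed at any step.

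\subsection{Further directions}

Our results concern equilibrium, and the proof uses the stationarity of the product state in
an essential way. We do not treat domain wall initial states, or drives that violate
Assumption~\ref{ass}(2). It would also be interesting to replace Assumption~\ref{ass}(1) by a
bracket condition involving $h$, so that on-site dephasing would be the only noise at
$\eps=0$. Finally, if $\varrho\in\fB$ does not commute with the charges, then the limiting
fields no longer commute, and one should obtain a quantum version of \eqref{eq:CSBE}.

\subsection{Notation}

On operators on a finite set $I$ of sites we use the scalar product
\[
\ip X{X'}:=\tr\big(\varrho_I^{1/2}X^*\varrho_I^{1/2}X'\big),\qquad\varrho_I=\varrho^{\otimes I},
\]
and its norm $\|\cdot\|$. It is a tensor product of one-site scalar products, and
$\omega(X)=\ip1X$. The map $X\mapsto X^*$ is an isometry. If $K$ commutes with $\varrho_I$,
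the adjoint of multiplication by $K$ is multiplication by $K^*$ on the same side.

With $\fr_{ij}:=\pi_iM_d(\C)\pi_j$, we have the orthogonal decomposition
$M_d(\C)=\C1\oplus\fq_\C\oplus\bigoplus_{i\ne j}\fr_{ij}$. Fix orthonormal bases $(q^\mu)$ of $\fq$
and of each $\fr_{ij}$, $i\ne j$, and call their elements \emph{letters}. A \emph{monomial} is a
product of letters at distinct sites, and its \emph{degree} is the number of letters. The
monomials form an orthonormal basis. The \emph{symbol} of a local operator $f$ is the
polynomial
\[
\hat f(\beta):=\ip{(1+\beta)^{\otimes I}}f,\qquad\beta\in\fq,
\]
where $I$ contains the support of $f$. It is obtained by replacing each letter $q^\mu$ by
$\ip\beta{q^\mu}$ and every other letter by $0$. We write $\lesssim$ and $O(\cdot)$ for bounds
with constants independent of $n$.

\subsection*{Outline}
In Section~\ref{sec:HC} we state the convergence of the semigroups and deduce
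Theorems~\ref{thm:one} and \ref{thm:many} from it. Section~\ref{sec:D} constructs $D$.
Section~\ref{sec:evol} derives the approximate equation for the Hopf--Cole transform, and
Section~\ref{sec:limit} passes to the limit. Appendix~\ref{app:uniq} proves uniqueness for the
Kolmogorov equation. Appendix~\ref{app:flux} contains the proofs of Lemma~\ref{lem:flux} and
Corollary~\ref{cor:SU}.

\section{The Hopf--Cole transform and proofs of Theorems~\ref{thm:one} and \ref{thm:many}}
\label{sec:HC}

We begin with a normalization. Let $V$ be an invariant operator on $\Lambda$, and let
$w\in\pi_i\C^d$ be a unit vector. Since $V$ commutes with $(ww^*)^{\otimes\Lambda}$, we have
$Vw^{\otimes\Lambda}=V(i)\,w^{\otimes\Lambda}$ for a scalar $V(i)$. By invariance, $V(i)$ does not
depend on $w$. Subtracting $\sum_ih(i)\pi_i[0]$ from $h$ changes the Hamiltonian by a
combination of the operators $\sum_x\pi_i[x]$. These commute with all the operators that occur
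in \eqref{eq:corr}, \eqref{eq:conv} and \eqref{eq:gen}, so the correlation functions are
unchanged. From now on we assume that
\begin{equation}\label{eq:norm}
h(i)=0\quad\text{for all }i .
\end{equation}

By Assumption~\ref{ass}(2), the translates of $\sum_kK_k^*K_k$ and of $\sum_kK_kK_k^*$ have the
same sum. Hence $L^*$ is again of the form \eqref{eq:gen}, with $(h,V_k,K_k,G)$ replaced by
$(-h,V_k,K_k^*,-G)$. In particular $L^*1=0$, so $\omega$ is stationary.

For $\phi\in C_c^\infty(\R;\fq)$ we define the microscopic Hopf--Cole transform
\[
E_\phi:=\bigotimes_xe_x,\qquad e_x:=1+\eps\,\phi(x/n).
\]
For the model \eqref{eq:ASEP} it is a multiple of $\exp(\sum_xc_x\eta[x])$ with $c_x=O(\eps)$.
Formally taking $\phi$ constant on a half-line gives G\"artner's exponential of the height
function. Since the spaces $\fq_v$ are orthogonal, we have, locally uniformly in $t$,
\begin{equation}\label{eq:Gram}
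\ip{E_{\phi^t}}{E_{\psi^t}}=\prod_x\Big(1+\frac1n\ip{\phi^t(x/n)}{\psi^t(x/n)}\Big)
\longrightarrow\ip{\sE_\phi}{\sE_\psi}.
\end{equation}
This lets us compare operators on the ring with elements of $\cF$, in the manner of \cite{KS}.

\begin{defn}
Let $t\in\R$. A sequence of operators $f_n$ converges to $f\in\cF$ \emph{weakly in the frame
$t$} if $\sup_n\|f_n\|<\infty$ and $\ip{E_{\phi^t}}{f_n}\to\ip{\sE_\phi}f$ for all $\phi$. It
converges \emph{strongly} if moreover $\|f_n\|\to\|f\|$.
\end{defn}

The $\sE_\phi$ span a dense subspace of the separable space $\cF$. So \eqref{eq:Gram} gives
the usual properties. Bounded sequences have weakly convergent subsequences, and the norm is
lower semicontinuous. Every $f\in\cF$ is a strong limit. A strongly convergent sequence is
eventually within any given distance of a fixed linear combination of the $E_{\phi^t}$.
Consequently, its scalar products with a weakly convergent sequence converge.

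\begin{thm}\label{thm:semi}
Let $D$ be given by Proposition~\ref{prop:FD}. For each $f\in\cF$ the Kolmogorov equation has a
unique solution $\cP_tf$. If $s\le t$ and $f_n\to f$ weakly in the frame $t$, then
$P^n_{t-s}f_n\to\cP_{t-s}f$ weakly in the frame $s$. The same holds for strong convergence.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:limit}, every subsequence has a further subsequence along which the
evolution of $f_n$ converges weakly to a solution. By Lemma~\ref{lem:uniq} there is at most
one solution. This proves everything except the last sentence.

By \eqref{eq:JG}, the velocity matrix of $L^*$ is $-\sV$. So the frame $-t$ of $L^*$ is the
frame $t$ of $L$. The part already proved, applied to $L^*$, gives an operator $\tilde\cP$ with
the following property: if $g_n\to g$ weakly in the frame $s$, then
$(P^n_{t-s})^*g_n\to\tilde\cP g$ weakly in the frame $t$. Passing to the limit in
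$\ip{g_n}{P^n_{t-s}f_n}$ for two strongly convergent sequences shows that
$\tilde\cP=\cP_{t-s}^*$. Now let $f_n\to f$ strongly, and take $g_n=P^n_{t-s}f_n$. Then
\[
\|g_n\|^2=\ip{(P^n_{t-s})^*g_n}{f_n}\to\ip{\cP_{t-s}^*\cP_{t-s}f}f=\|\cP_{t-s}f\|^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:many}]
Let $W=e^{iY^n_t(\phi)}$ and $W'=e^{iY^n_t(\psi)}$. These are tensor products of one-site
unitaries commuting with $\varrho$, so $X\mapsto WXW'$ is unitary. Expanding each factor to
second order in $\eps$ gives
\[
\ip{E_{\chi_1^t}}{W^*E_{\chi_2^t}W'^*}\to\ip{\sE_{\chi_1}}{e^{-iY(\phi+\psi)}\sE_{\chi_2}}.
\]
The order of the factors plays no role here, because $\omega$ is a trace on $\fB$. By unitarity,
$W^*E_{\chi_2^t}W'^*$ converges strongly. It follows that if $f_n\to f$ strongly in the frame
$t$, then $Wf_nW'\to e^{iY(\phi+\psi)}f$ weakly, and by unitarity again strongly. Using this fact
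and Theorem~\ref{thm:semi} alternately, we get
\[
\mathsf C_n\to\big\langle1,\,F_1\,\cP_{t_2-t_1}(F_2\cdots\cP_{t_k-t_{k-1}}F_k)\big\rangle,
\qquad F_j=e^{iY(\phi_j+\psi_j)} .
\]
Also, $Y^n_t(\psi)\to Y(\psi)$ strongly in the frame $t$, which gives the limit of the two-point
function. So (2) follows from (1).

We turn to (1). Uniqueness gives the semigroup property. The relations $\|\cP_t\|\le1$ and
$\cP_t1=\cP_t^*1=1$ are inherited from $P^n_t$; see \eqref{eq:energy}. If $p$ is a linear
combination of the functions $e^{iY(\phi)}$, the previous paragraph shows that $|p|^2$ is a
strong limit of positive operators $p_n^*p_n$. Since $P^n_t$ preserves positivity,
$\ip{|\tilde p|^2}{\cP_t|p|^2}\ge0$ for any two such combinations. These combinations are dense
in $L^4$, so $\cP_t$ preserves positivity.

Finally, let $f_v$ be a function of $\Pi_vY$. Taking $\phi$ with values in $\fq_v$ in
\eqref{eq:K} shows that the conditional expectation of $\cP_tf_v$ given $\Pi_vY$ solves the
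Kolmogorov equation of the $v$-th component. The function $\sE_\phi$ factorizes over $v$, and
$\bar D$, $\bar\Gamma$ do not couple different $v$. By the product rule, the product of these
solutions solves the full equation with initial value $\prod_vf_v$. Uniqueness then shows that
$\cP_t$ is a tensor product over $v$, which is the claimed independence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:one}]
Let $\fB$ be the diagonal $2\times2$ matrices, so that $\fq$ is spanned by the unit vector
$q=(\eta-\rho)/\sqrt{\rho(1-\rho)}$. With $K=\sigma^-[0]\sigma^+[1]$, the generator
\eqref{eq:ASEP} is \eqref{eq:gen} for
\[
V_1=\frac{K+K^*}{\sqrt2},\qquad V_2=\frac{i(K-K^*)}{\sqrt2},\qquad V_3=\sqrt\nu\,\eta[0],
\qquad K_1=\sqrt\gamma\,K .
\]
We have $T_{01}=1+K+K^*-K^*K-KK^*$ and $[K,K^*]=\eta[1]-\eta[0]$. So Assumption~\ref{ass}
holds, with $G=-\gamma\eta[0]$. The particle current at density $\rho'$ is
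$\gamma\rho'(1-\rho')$, which gives $\sV=\gamma(1-2\rho)$ and $\Gamma=-\lambda$. By
Theorem~\ref{thm:many}, $Y^n$ converges to a process that depends only on $D$ and $\lambda$. The
inequalities for $D$ are proved in Remark~\ref{rem:D}.

To identify the process, apply Theorem~\ref{thm:many} to the classical ASEP at density
$\frac12$ with rates $D+2\lambda\eps$ and $D$. By Remark~\ref{rem:D}, it has the same
parameters $D$ and $\lambda$. For this chain \eqref{eq:corr} is the joint characteristic
function of the classical density field. By the main theorem of \cite{BG}, that field converges
in law to the stationary Hopf--Cole solution of \eqref{eq:SBE}.
\end{proof}

\section{Dirichlet form bounds and the diffusion matrix}\label{sec:D}

Write $i\sim j$ if $i\ne j$ and $V_k(i)=V_k(j)$ for all $k$. For an interval $I$ with at least
two sites, let
\[
\cK_I:=\operatorname{span}\big\{e^{\otimes I}:\ e\in\fB,\ \text{or }e\in\fr_{ij}\text{ with }i\sim j\big\}.
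\]
Let $\nabla_x$ act on the sites $x,x+1$ as the orthogonal projection onto
$\cK_{\{x,x+1\}}^\perp$. Its action on a monomial $\zeta$ is simple. If the factors at $x$ and
$x+1$ both lie in $\fB$, or both lie in the same $\fr_{ij}$ with $i\sim j$, then
$\nabla_x\zeta=\frac12(\zeta-\zeta')$, where $\zeta'$ has the two factors exchanged. Otherwise
$\nabla_x\zeta=\zeta$. On operators on $I$, the common kernel of the $\nabla_x$ with
$\{x,x+1\}\subset I$ is $\cK_I$.

Let $\cC$ be the span of the operators $\nabla_xp$, where $x\in\Z$ and $p$ is a local operator
on $\Z$. Any monomial with a letter outside $\fq$ lies in $\cC$: apply $\nabla_x$ at the
rightmost such letter. So does the difference of two monomials made of the same letters from
$\fq$. Therefore
\begin{equation}\label{eq:C}
\cC=\{f\text{ local}:\ \hat f\equiv0\}.
\end{equation}

We will use formal sums
\begin{equation}\label{eq:Theta}
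\Theta=\sum_{x\in\Z}x\,\alpha[x]+\sum_{x\in\Z}\tau^xg,\qquad\alpha\in\fq_\C,\quad g\text{ local},
\end{equation}
and we call $\alpha$ the \emph{slope} of $\Theta$. The expressions $\nabla_x\Theta$,
$\ell^*\Theta$, $[V_k,\Theta]$, and $\ip\Theta f$ for $f\in\cC$, contain only finitely many
nonzero terms. We have $\nabla_x\Theta=\tau^x\nabla_0\Theta$ and
$\ip\Theta{\tau f}=\ip\Theta f$. Our aim in this section is the following
fluctuation--dissipation decomposition.

\begin{prop}\label{prop:FD}
There is a real matrix $D$ on $\fq$, with positive definite symmetric part, such that the
following holds. For every $\delta>0$ there are local operators $g_\alpha$, $p_\alpha$ and
$f_\alpha\in\cC$, linear in $\alpha\in\fq$, with $\omega(g_\alpha)=0$,
$\|p_\alpha\|\le\delta|\alpha|$ and
\begin{equation}\label{eq:FD}
\ell^*\Big(\sum_xx\,\alpha[x]+\sum_x\tau^xg_\alpha\Big)
=(D\alpha)[0]-(D\alpha)[1]+\nabla_0p_\alpha+\tau f_\alpha-f_\alpha .
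\end{equation}
\end{prop}

We first compare $\ell$ with $\nabla$.

\begin{lemma}\label{lem:ell}
Put $|X|_\Lambda:=\sum_{x=0}^{r-1}\|\nabla_xX\|$. For all operators $X,X'$,
\begin{equation}\label{eq:sector}
\|\ell X\|\lesssim|X|_\Lambda,\qquad|\ip{X'}{\ell X}|\lesssim|X'|_\Lambda|X|_\Lambda,\qquad
\|\nabla_0X\|^2\lesssim\sum_k\sum_{x=0}^{r-1}\|[\tau^xV_k,X]\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
All the maps involved act on a fixed finite-dimensional tensor factor, so it is enough to
compare kernels. If the algebra generated by the $V_k$ contains all $\pi_i[0]$, then no pair
satisfies $i\sim j$, because $V\mapsto V(i)$ is multiplicative. Otherwise at most one $d_i$
exceeds $1$. Then each $e\in\fr_{ij}$ with $i\ne j$ has rank at most one, and for Hermitian
invariant $V$,
\begin{equation}\label{eq:rankone}
[V,e^{\otimes\Lambda}]=(V(i)-V(j))\,e^{\otimes\Lambda}.
\end{equation}
In both cases, by \eqref{eq:norm}, $h$ and all $V_k$ commute with $\cK_\Lambda$. So $\ell$ and
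$\ell^*$ vanish on $\cK_\Lambda$, which proves the first two bounds.

Suppose now that $X$ commutes with $\tau^xV_k$ for all $k$ and $0\le x<r$. Then $X$ commutes
with the transposition and with all $\pi_i[x]-\pi_i[x+1]$ on every bond of $\Lambda$. Hence its
tensor factor on $\Lambda$ lies in the span of the $e^{\otimes\Lambda}$, with $e$ in $\fB$ or in
some $\fr_{ij}$. The components with $i\ne j$ and $i\not\sim j$ vanish, by commutation with
$\pi_i[0]$ in the first case and by \eqref{eq:rankone} in the second. Thus $\nabla_0X=0$.
\end{proof}

On the ring, put $\cE(X):=\sum_x\|\nabla_xX\|^2$ and $\|X\|_1^2:=\|X\|^2+n^2\cE(X)$. Let
$\|\cdot\|_{-1}$ be the dual norm. For invariant $K$,
\[
-\ip X{(\cD[K]+\cD[K^*])X}=\tfrac12\|[K,X]\|^2+\tfrac12\|[K^*,X]\|^2 .
\]
Together with the form of $L^*$ and \eqref{eq:sector}, this gives $-\Re\ip X{LX}\ge c\,\cE(X)$.
Consequently
\begin{equation}\label{eq:energy}
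\|P^n_tX\|^2+2c\int_0^tn^2\cE(P^n_sX)\,ds\le\|X\|^2 .
\end{equation}

The next lemma replaces Varadhan's characterization of closed forms. For $f\in\cC$, let
\[
\tn f:=\inf\big\{\|p\|:\ f=\nabla_0p+\tau f'-f',\ p\text{ local},\ f'\in\cC\big\}.
\]
This is a finite seminorm on $\cC$.

\begin{lemma}\label{lem:dual}
For $f\in\cC$ we have $\tn f\le\sup\{|\ip\Theta f|:\|\nabla_0\Theta\|\le1\}$, where $\Theta$ ranges
over the sums \eqref{eq:Theta}.
\end{lemma}

\begin{proof}
For a translation invariant linear functional $\Phi$ on $\cC$, call
$\sum_\zeta|\Phi(\nabla_0\zeta)|^2$ its \emph{energy}, where $\zeta$ runs over the monomials. The
energy is the square of the norm of $\Phi$ with respect to $\tn\cdot$. The energy of
$\ip\Theta\cdot$ is $\|\nabla_0\Theta\|^2$. By the Hahn--Banach theorem there is a translation
invariant $\Phi$ of energy at most $1$ with $\Phi(f)=\tn f$. So it suffices to approximate any
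$\Phi$ of finite energy, in energy, by functionals $\ip\Theta\cdot$.

Each $\nabla_x$ preserves the multiset of letters of a monomial, and the energy is a sum over
multisets. We may thus assume that $\Phi$ is carried by a single multiset, with $k\ge1$ letters.
Note that a finitely supported function on the translation classes of monomials defines a
functional $\ip\Theta\cdot$ with slope $0$.

If some letter lies outside $\fq$, then $\Phi(\zeta)$ is defined for each monomial and depends only
on its class. Every class has a representative with $\nabla_0\zeta=\zeta$, and at most $2k$
representatives with $\nabla_0\zeta\neq0$. So the energy is comparable to the sum of
$|\Phi(\zeta)|^2$ over classes, and truncation gives the approximation.

If all letters lie in $\fq$, then $\Phi(\zeta-\zeta')=F(\zeta)-F(\zeta')$ for some function $F$. By
translation invariance, $F(\tau\zeta)-F(\zeta)$ is a constant $c$. For $k=1$ this means that
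$\Phi=\ip{\sum_xx\alpha[x]}\cdot$ for some $\alpha$. Let $k\ge2$. A monomial whose letters are far
apart is carried to its translate by $k$ exchanges. There are infinitely many such paths which
are disjoint modulo translations, so finite energy forces $c=0$. After labelling the letters,
$F$ becomes a function with finite Dirichlet sum on the following graph. The vertices are the
$k$-tuples of distinct integers modulo translations, and the edges are the exchanges of two
neighbouring sites.

This graph has bounded degree. Its inclusion into $\Z^k/\Z(1,\dots,1)\cong\Z^{k-1}$ is a rough
isometry, because two tuples at bounded distance differ by boundedly many exchanges. On
$\Z^{k-1}$, every harmonic function with finite Dirichlet sum is constant \cite[Ch.~9]{LP}.
This property is preserved by rough isometries between graphs of bounded degree \cite{So}. A
function that is orthogonal, in the Dirichlet form, to all finitely supported functions is
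harmonic. Hence $F$ is a limit of finitely supported functions in the Dirichlet seminorm.
Averaging these over the relabellings of equal letters completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:FD}]
Let $\cX$ be the Hilbert space obtained from the sums \eqref{eq:Theta} with the seminorm
$\|\nabla_0\Theta\|$. For $\beta\in\fq_\C$ we have $\beta[1]-\beta[0]=2\nabla_0\beta[1]$ and
\begin{equation}\label{eq:slope}
\ip\Theta{\beta[1]-\beta[0]}=\ip{\operatorname{slope}\Theta}\beta .
\end{equation}
So the slope extends continuously to $\cX$. Let $\cX_0$ be its kernel. The range of $\ell^*$ lies
in $\cC$ by \eqref{eq:C}, and we may define
\[
\fa(\Theta',\Theta):=-\ip{\Theta'}{\ell^*\Theta}.
\]
This form is bounded on $\cX$ by \eqref{eq:sector}. It is also coercive by \eqref{eq:sector},
since $\Re\fa(\Theta,\Theta)=\frac12\sum_k\|[V_k,\Theta]\|^2$ and $\|[\tau^xV_k,\Theta]\|$ does not
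depend on $x$. By the Lax--Milgram theorem, there is a unique $\Theta_\alpha\in\cX$ of slope
$\alpha$ such that $\fa(\cdot,\Theta_\alpha)$ vanishes on $\cX_0$. We define $D$ by
\begin{equation}\label{eq:D}
\fa(\Theta',\Theta_\alpha)=\ip{\operatorname{slope}\Theta'}{D\alpha}\qquad\text{for all }\Theta'\in\cX .
\end{equation}
Taking $\Theta'=\Theta_\alpha$ gives $\Re\ip\alpha{D\alpha}\ge c|\alpha|^2$. The matrix $D$ is real
because $\nabla_0$ and $\ell^*$ commute with $X\mapsto X^*$.

Let $\alpha$ be a basis vector of $\fq$, and let $\Theta$ be a sum \eqref{eq:Theta} of slope
$\alpha$ which is close to $\Theta_\alpha$. We may assume $\omega(g)=0$. Put
$f=\ell^*\Theta+(D\alpha)[1]-(D\alpha)[0]\in\cC$. By \eqref{eq:slope} and \eqref{eq:D},
$\ip{\Theta'}f=\fa(\Theta',\Theta_\alpha-\Theta)$ for all $\Theta'$. Lemma~\ref{lem:dual} shows that
$\tn f$ can be made as small as we wish. This is \eqref{eq:FD} for basis vectors, and we extend
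it by linearity.
\end{proof}

\begin{rem}\label{rem:D}
For the model \eqref{eq:ASEP}, let $X=\sum_xx\,q[x]$, and let $\mathfrak s$ be the symmetric part
of $\fa$. The dissipative part of $\ell^*$ maps $X$ to $q[0]-q[1]$. By \eqref{eq:slope},
$\mathfrak s(X,X)=1$ and $X$ is $\mathfrak s$-orthogonal to $\cX_0$. Hence
\[
D=\mathfrak s(\Theta_q,\Theta_q)=1+\mathfrak s(\Theta_q-X,\Theta_q-X)\ge1 .
\]
Equality holds if and only if $\ip{\sum_x\tau^xg}{[h,X]}=0$ for all local $g$. For the XXZ chain
with $J_0\ne0$, the choice $g=[h,X]$ gives $\|g\|^2>0$, so $D>1$. For $h=0$ and a general
symmetric hopping rate, the same computation shows that $D$ equals that rate.
\end{rem}

\section{Evolution of the Hopf--Cole transform}\label{sec:evol}

The profiles in this section may depend on $n$. We call a family of profiles \emph{bounded} if
each derivative is uniformly bounded, and if the supports are covered by a bounded number of
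unit intervals within distance $O(\sqrt n)$ of the origin. All estimates are uniform over
bounded families.

Given $\phi$, let $M_x$ be the linear map on $M_d(\C)$ that sends $1$ to $e_x$ and fixes every
letter. Put $\cM=\cM_\phi:=\bigotimes_xM_x$. Then $E_\phi=\cM1$ and $\omega\circ M_x=\omega$. For
$\kappa:\R^k\to\fq^{\otimes k}$ and $\theta:\R\to\fq\otimes\fq$, define
\[
I_k(\kappa):=\eps^k\!\!\sum_{x_1,\dots,x_k\text{ distinct}}\!\!
\kappa\Big(\frac{x_1}n,\dots,\frac{x_k}n\Big)[x_1,\dots,x_k],\qquad
Q(\theta):=\sum_x\theta(x/n)[x,x+1],
\]
where the brackets place the tensor factors at the indicated sites. We write $\partial_\psi$
for the derivative with respect to $\phi$ in the direction $\psi$. Then
\begin{equation}\label{eq:der}
\partial_{\psi_1}\cdots\partial_{\psi_k}E_\phi=\cM I_k(\psi_1\otimes\dots\otimes\psi_k).
\end{equation}
The next proposition is the microscopic counterpart of \eqref{eq:limitgen}.

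\begin{prop}\label{prop:evol}
Fix $\delta>0$, take $g_\alpha$ from Proposition~\ref{prop:FD}, and set
\[
\Psi_\phi:=\cM\Big(1+n^{-3/2}\sum_y\tau^yg_{\phi'(y/n)}\Big).
\]
Then
\begin{equation}\label{eq:close}
\|\Psi_\phi-E_\phi\|+\|\partial_\psi(\Psi_\phi-E_\phi)\|=O(1/n),
\end{equation}
and, with a constant $C$ independent of $\delta$,
\begin{equation}\label{eq:evol}
\Big\|n^2L^*\Psi_\phi+\sqrt n\,\partial_{\sV\phi'}\Psi_\phi
-\cM\Big(I_1\big(D\phi''-\Gamma(\phi,\phi)'\big)-Q(\Gamma^{\mathsf T}\phi')\Big)\Big\|_{-1}
\le C\delta+o(1).
\end{equation}
\end{prop}

We prepare the proof with two lemmas.

\begin{lemma}\label{lem:M}
Let $p$ and $p_x$ be operators of degree at most $k$. With constants depending on $k$,
\begin{equation}\label{eq:M}
\|\cM p\|\lesssim\|p\|,\qquad
\Big\|\sum_x(\cM\nabla_x-\nabla_x\cM)p_x\Big\|\lesssim n^{-3/2}\Big(\sum_x\|p_x\|^2\Big)^{1/2}.
\end{equation}
In particular,
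\begin{equation}\label{eq:Mgrad}
\Big\|\cM\sum_x\nabla_xp_x\Big\|_{-1}\lesssim\frac1n\Big(\sum_x\|p_x\|^2\Big)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
For $c\in\C$ and a combination $w$ of letters,
\[
\|M_x(c+w/\sqrt2)\|^2\le\big(1+\tfrac2n|\phi(x/n)|^2\big)\big(|c|^2+\|w\|^2\big).
\]
Taking the tensor product gives $\|\cM p\|\le C2^{k/2}\|p\|$.

The map $M_x\otimes M_x$ commutes with $\nabla_x$, and $M_{x+1}-M_x=O(n^{-3/2})$. So
$C_x:=\nabla_x-\cM^{-1}\nabla_x\cM$ is a two-site map of norm $O(n^{-3/2})$. Its range is
orthogonal to $1\otimes1$. Every monomial of $C_xp_x$ therefore has a letter at $x$ or $x+1$, and
has degree at most $k+2$. A given monomial occurs for at most $2(k+2)$ values of $x$, so
$\|\sum_xC_xp_x\|^2\lesssim\sum_x\|C_xp_x\|^2$. This proves \eqref{eq:M}. The bound
\eqref{eq:Mgrad} follows, since by the Cauchy--Schwarz inequality
\begin{equation}\label{eq:CS}
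\Big\|\sum_x\nabla_xX_x\Big\|_{-1}\le\frac1n\Big(\sum_x\|X_x\|^2\Big)^{1/2}.\qedhere
\end{equation}
\end{proof}

We will often use the following consequences. Let $f_x$ be supported within a fixed distance
of $x$, with $\|f_x\|\le B$, and let $f_x=0$ for all but $O(n)$ sites. Then
\begin{subequations}
\begin{align}
\big\|\cM\textstyle\sum_xf_x\big\|&\lesssim nB&&\text{always},\label{eq:R1}\\
\big\|\cM\textstyle\sum_xf_x\big\|&\lesssim n^{1/2}B&&\text{if all }\omega(f_x)=0,\label{eq:R2}\\
\big\|\cM\textstyle\sum_xf_x\big\|_{-1}&\lesssim n^{-1/2}B&&\text{if all }f_x\in\cC .\label{eq:R3}
\end{align}
\end{subequations}

The second lemma is a static form of the second order Boltzmann--Gibbs principle \cite{GJ}.
Averaging one factor at a time is a device from \cite{GJS}.

\begin{lemma}\label{lem:BG}
Let $k\ge2$ and $p=\sum_xc_x\,q^{\mu_1}[x]\cdots q^{\mu_k}[x+k-1]$, where $|c_x|\le1$ and only $O(n)$
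of the $c_x$ are nonzero. For $1\le m\le n$, let $p^{(m)}$ be obtained by replacing the last factor
by $\frac1m\sum_{j=0}^{m-1}q^{\mu_k}[x+k-1+j]$. Then
\[
\|\cM(p-p^{(m)})\|_{-1}\lesssim\sqrt{m/n},\qquad\|\cM p\|_{-1}\lesssim1 .
\]
If $k\ge3$, then $\|\cM p\|_{-1}\lesssim n^{-1/6}$.
\end{lemma}

\begin{proof}
We have $q^\mu[y]-q^\mu[y+1]=2\nabla_yq^\mu[y]$. Moving the last letter to the right one step at a
time, we write $p-p^{(m)}=\sum_y\nabla_yp_y$, where the $p_y$ together contain $O(nm)$ distinct
monomials with bounded coefficients. Now \eqref{eq:Mgrad} gives the first bound. Since
$\|p^{(m)}\|^2\lesssim n/m$, the choice $m=n$ gives the second.

If $k\ge3$, we also average the first letter over $m$ sites to its left, at no greater cost.
The second letter stays in place, so the resulting monomials are distinct, and the result has
squared norm $O(n/m^2)$. Take $m=\lfloor n^{2/3}\rfloor$.
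\end{proof}

\subsection{Proof of Proposition~\ref{prop:evol}}

Write $g_y=\tau^yg_{\phi'(y/n)}$. These operators have mean zero, so $n^{-3/2}\sum_yg_y$ has bounded
degree and norm $O(1/n)$. Differentiating $\cM$ inserts the letter $\eps\psi(x/n)$ at an empty
site $x$, summed over $x$. This operation is bounded on operators of bounded degree. So
\eqref{eq:close} follows from Lemma~\ref{lem:M}. In particular,
\begin{equation}\label{eq:step0}
\sqrt n\,\partial_{\sV\phi'}\Psi_\phi\approx\sqrt n\,\cM I_1(\sV\phi'),
\end{equation}
where $\approx$ means that the difference tends to $0$ in $\|\cdot\|_{-1}$ for fixed $\delta$.

Several times we will \emph{freeze} $\cM$ on a bounded window $I\ni x$, that is, replace every
$M_y$ with $y\in I$ by $M_x$. This changes a map on $I$ by $O(n^{-3/2})$. By \eqref{eq:C}, an
operator on $I$ lies in $\cC$ exactly when it is orthogonal to $e^{\otimes I}$ for all $e\in\fB$.
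Hence $M_x^{\otimes I}$ and its inverse preserve this property.

\smallskip
\noindent\textbf{Step 1: the term $\ell$.}
We have $\ell_x^*\Psi_\phi=0$ for all but $O(n)$ sites $x$. Fix one of the other sites, and put
$\alpha=\phi'(x/n)$. Let $\Theta^\alpha$ be the formal sum in \eqref{eq:FD}, and let $X_x$ be the
sum of those terms of $\tau^x\Theta^\alpha$ whose support meets $\Lambda+x$. We claim that
\begin{equation}\label{eq:ellx}
\ell_x^*\Psi_\phi=\ell_x^*\big(n^{-3/2}\cM X_x+R_x\big),\qquad\|R_x\|=O(n^{-2}).
\end{equation}
Indeed, $\ell^*e_x^{\otimes\Lambda}=0$ and $e_{x+j}=e_x+n^{-3/2}j\alpha+O(n^{-5/2})$. This accounts for
$E_\phi$. For $y$ near $x$ we replace $\phi'(y/n)$ by $\alpha$ in $g_y$, at a cost
$O(n^{-5/2})$. For each of the $O(n)$ other values of $y$, the operator $n^{-3/2}\cM g_y$ is within
$O(n^{-3})$ of the kernel of $\ell_x^*$, by freezing. This proves \eqref{eq:ellx}. By
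\eqref{eq:sector}, $\|n^2\sum_x\ell_x^*R_x\|_{-1}=O(n^{-1/2})$.

By freezing on $\Lambda+x$, the difference $\cM^{-1}\ell_x^*\cM X_x-\ell_x^*X_x$ is the sum of an
element of $\cC$ of norm $O(\eps)$ and a mean zero operator of norm $O(n^{-3/2})$. So
\eqref{eq:R2} and \eqref{eq:R3} give
\[
n^2\sum_x\ell_x^*\Psi_\phi\approx\sqrt n\,\cM\sum_x\tau^x\ell^*\Theta^{\phi'(x/n)} .
\]
Now insert \eqref{eq:FD} and sum by parts. The gradient term gives $\cM I_1(D\phi'')+O(1/n)$. The
term $\tau f_\alpha-f_\alpha$ is negligible by \eqref{eq:R3}. For the remaining term, the product
structure gives
$\|\cM\tau^xp_\alpha\|\le\|E_\phi\|(\|p_\alpha\|+O(\eps))$. We use this together with the second
bound in \eqref{eq:M} and with \eqref{eq:CS}. Altogether,
\begin{equation}\label{eq:step1}
\Big\|n^2\sum_x\ell_x^*\Psi_\phi-\cM I_1(D\phi'')\Big\|_{-1}\le C\delta+o(1).
\end{equation}

\smallskip
\noindent\textbf{Step 2: the drive acting on $E_\phi$.}
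Let $bX:=a^*X-(G-\tau G)X$. The added terms telescope, so $\sum_xb_x=\sum_xa_x^*$. For $e\in\fB$
we have $a\,e^{\otimes\Lambda}=0$, and $b\,e^{\otimes\Lambda}=0$ by Assumption~\ref{ass}(2). Hence
\[
f_x:=n^{3/2}\cM^{-1}b_xE_\phi
\]
is a bounded operator on $\Lambda+x$, which vanishes for all but $O(n)$ sites. Moreover,
\begin{equation}\label{eq:sumzero}
\sum_x\omega(f_x)=n^{3/2}\sum_x\ip{a_x1}{E_\phi}=0 .
\end{equation}

We compute the symbol of $f_x$ for small $\beta$. Here $\phi$ and $\phi'$ are evaluated at $x/n$.
Put
\[
e':=(M_x^{-1})^*(1+\beta)=1-\eps\ip\phi\beta+\beta,\qquad
s_y:=\frac{\varrho\,e_ye'}{\tr(\varrho\,e_ye')} .
\]
For $y\in\Lambda+x$ the denominator is $1+O(n^{-3/2})$. We freeze $\cM^{-1}$ and use
$a\,e'^{\otimes\Lambda}=0$, so that only the term $G-\tau G$ in $b$ contributes. This gives
\[
\hat f_x(\beta)=n^{3/2}\Big(\tr\big(G\,s_{x+1}\otimes\dots\otimes s_{x+r}\big)
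-\tr\big(G\,s_x\otimes\dots\otimes s_{x+r-1}\big)\Big)+O(n^{-3/2}).
\]
In terms of the function $\cG$ defined in \eqref{eq:cG}, Taylor's formula yields
\[
\hat f_x(\beta)=\Big\langle\phi',\nabla_1\cG\Big(\eps\phi,\frac\beta{1-\eps\ip\phi\beta}\Big)\Big\rangle+O(1/n).
\]
All expressions are smooth in $\beta$, and the error bound also holds for the derivatives in
$\beta$. By \eqref{eq:Taylor}, the linear and quadratic parts of the polynomial $\hat f_x$ are
\[
-\ip{\sV\phi'+2\eps\Gamma(\phi,\phi')}\beta+O(1/n)\qquad\text{and}\qquad
-\ip{\phi'}{\Gamma(\beta,\beta)}+O(\eps).
\]

By \eqref{eq:C} and \eqref{eq:R3}, we may replace $f_x$ by a bounded combination of the monomials
$q^{\mu_1}[x]\cdots q^{\mu_k}[x+k-1]$, $0\le k\le r+1$, that has the same symbol. The terms with $k=0$
cancel by \eqref{eq:sumzero}. The error in the terms with $k=1$ is negligible by
\eqref{eq:R2}. The error in the terms with $k=2$, and all terms with $k\ge3$, are negligible by
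Lemma~\ref{lem:BG}. Thus
\begin{equation}\label{eq:step2}
n^{3/2}\sum_xa_x^*E_\phi\approx-\cM\Big(\sqrt n\,I_1(\sV\phi')+I_1\big(\Gamma(\phi,\phi)'\big)
+Q(\Gamma^{\mathsf T}\phi')\Big).
\end{equation}

\smallskip
\noindent\textbf{Step 3: the drive acting on the correction.}
It remains to show that
\begin{equation}\label{eq:step3}
\sum_y\sum_xb_x\cM g_y\approx0 .
\end{equation}
Choose $w$ such that every $g_\alpha$ is supported in $[-w+r,w-r]$. For the terms with
$|x-y|\le w$ we use
\[
\sum_{|x-y|\le w}b_xX=\sum_{|x-y|\le w}a_x^*X-\big(\tau^{y-w}G-\tau^{y+w+1}G\big)X .
\]
Freeze $\cM$ and $\cM^{-1}$ at $y$ on $I=[y-w,y+w+r]$. The error is negligible by \eqref{eq:R1}. The
operator $X=M_y^{\otimes I}g_y$ has the factor $e_y^{\otimes r}$ on the support of each of the two
copies of $G$. So their contributions to the scalar product with any $e^{\otimes I}$, $e\in\fB$,
cancel. The terms $a_x^*X$ are orthogonal to $e^{\otimes I}$ as well. The frozen sum is therefore a
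bounded element of $\cC$, and \eqref{eq:R3} applies.

For $|x-y|>w$ we have $b_x\cM g_y=n^{-3/2}\cM(f_xg_y)$. Split $f_x$ into $f_x-\omega(f_x)$ and
$\omega(f_x)$. In the sum of the $O(n^2)$ operators $(f_x-\omega(f_x))g_y$, each monomial occurs a
bounded number of times, so this sum has norm $O(n)$. By \eqref{eq:sumzero},
$\sum_{x:|x-y|>w}\omega(f_x)=O(1)$, so the other part has norm $O(\sqrt n)$. After multiplication by
$n^{-3/2}$ both are negligible. This proves \eqref{eq:step3}.

Adding \eqref{eq:step0}, \eqref{eq:step1}, \eqref{eq:step2} and \eqref{eq:step3} gives
\eqref{eq:evol}.\qed

\section{Identification of the limit}\label{sec:limit}

We now prove the statement that was used in Theorem~\ref{thm:semi}.

\begin{prop}\label{prop:limit}
Let $f_n\to f$ weakly in the frame $t$, and put $u^n_s=P^n_sf_n$. Every subsequence has a further
subsequence along which, for all $s\ge0$, $u^n_s$ converges weakly in the frame $t-s$ to some
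$u_s\in\cF$. The limit solves the Kolmogorov equation with initial value $f$.
\end{prop}

Fix $S>0$. By \eqref{eq:energy},
\begin{equation}\label{eq:apriori}
\sup_s\|u^n_s\|^2+\int_0^S\|u^n_s\|_1^2\,ds\lesssim1 .
\end{equation}
For $\phi\in C_c^\infty(\R;\fq)$ write $\phi_s:=\phi^{t-s}$. This is a bounded family for $s\in[0,S]$,
and $\partial_s\phi_s=\sqrt n\,\sV\phi_s'$. Proposition~\ref{prop:evol} with $\delta=1$ and
Lemma~\ref{lem:BG} give, for any bounded family of profiles $\psi$,
\begin{equation}\label{eq:crude}
\big\|n^2L^*\Psi_\psi+\sqrt n\,\partial_{\sV\psi'}\Psi_\psi\big\|_{-1}\lesssim1 .
\end{equation}
We will also differentiate limits with respect to the profile, along finite-dimensional
families. This is legitimate because, by \eqref{eq:der} and Lemma~\ref{lem:M}, the derivatives of
$E_\phi$ of each order are bounded uniformly in $n$.

The first lemma transfers the energy bound to the limit.

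\begin{lemma}\label{lem:H1}
If $X_n\to X$ weakly in some frame, then $\fE(X)\le4\liminf_nn^2\cE(X_n)$.
\end{lemma}

\begin{proof}
Let the frame be $t$, and take finitely many pairs of test functions $\phi_j,\psi_j$. By summation
by parts and \eqref{eq:M},
\[
\cM_{\phi_j^t}I_1\big((\psi_j^t)'\big)
=2\sqrt n\sum_x\nabla_x\,\cM_{\phi_j^t}\big(\psi_j^t(x/n)[x]\big)+o(1)
\]
in norm. As in \eqref{eq:Gram},
\[
\frac1n\sum_x\Big\|\sum_j\cM_{\phi_j^t}\big(\psi_j^t(x/n)[x]\big)\Big\|^2
\to\Big\|\sum_j\psi_j\otimes\sE_{\phi_j}\Big\|^2_{L^2(\R;\fq)\otimes\cF}.
\]
Pair the first identity with $X_n$ and sum over $j$. By \eqref{eq:der} and the Cauchy--Schwarz
inequality,
\[
\Big|\sum_j\int\ip{\psi_j'}{X^{(1)}_{\phi_j}}\,dx\Big|
\le2\liminf_nn\,\cE(X_n)^{1/2}\,\Big\|\sum_j\psi_j\otimes\sE_{\phi_j}\Big\| .
\]
If the $\liminf$ is finite, the Riesz theorem represents the left side by an element of
$L^2(\R;\fq)\otimes\cF$. Expanding in powers of $\phi$ identifies this element, chaos by chaos, with
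$-\partial_x\fD_xX$.
\end{proof}

The second lemma removes the interaction between different velocities. For a kernel $\kappa$
and a velocity $v$, let $\kappa_{v,s}$ be the translate of $\kappa$ by $v\sqrt n(t-s)$ in every
variable.

\begin{lemma}\label{lem:avg}
Let $k\in\{1,2\}$, and let $\kappa:\R^k\to\fq^{\otimes k}$ be Riemann integrable with compact support.
If the values of $\kappa$ are orthogonal to $\fq_v^{\otimes k}$, then
\begin{equation}\label{eq:avg}
\int_0^S\ip{\cM_{\phi_s}I_k(\kappa_{v,s})}{u^n_s}\,ds\to0 .
\end{equation}
\end{lemma}

\begin{proof}
Take $\chi\in C_c^\infty(\R;\fq)$ and put $\psi_s=\phi_s+\chi_{v,s}$. Then
\[
\partial_s\psi_s=\sqrt n\,\sV\psi_s'+\sqrt n\,(v-\sV)\chi_{v,s}' .
\]
By \eqref{eq:crude},
\[
\frac d{ds}\ip{\Psi_{\psi_s}}{u^n_s}
=\sqrt n\,\ip{\partial_{(v-\sV)\chi_{v,s}'}\Psi_{\psi_s}}{u^n_s}+O(\|u^n_s\|_1).
\]
Integrate over $[0,S]$ and divide by $\sqrt n$. By \eqref{eq:close} and \eqref{eq:apriori},
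\[
\int_0^S\ip{\partial_{(v-\sV)\chi_{v,s}'}E_{\phi_s+\chi_{v,s}}}{u^n_s}\,ds\to0 .
\]
Now take $\chi=z_1\chi_1+z_2\chi_2$, and differentiate at $z=0$, once in $z_1$, or once in each
variable. This proves \eqref{eq:avg} for
\[
\kappa=(v-\sV)\chi_1'\qquad\text{and}\qquad
\kappa=(v-\sV)\chi_1'\otimes\chi_2+\chi_1\otimes(v-\sV)\chi_2' .
\]
On $\fq_{v_1}\otimes\dots\otimes\fq_{v_k}$, these kernels arise by applying the operator
$\sum_j(v-v_j)\partial_j$. Unless all $v_j=v$, its Fourier multiplier is nonzero almost
everywhere. So these kernels span a dense subspace of $L^2(\R^k;(\fq_v^{\otimes k})^\perp)$. For a
Riemann integrable $\kappa$, Lemma~\ref{lem:M} bounds the $\limsup$ of the absolute value of the
integral in \eqref{eq:avg} by $C\|\kappa\|_{L^2}$. The lemma follows by approximation.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:limit}}

We have
\begin{equation}\label{eq:ds}
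\frac d{ds}\ip{\Psi_{\phi_s}}{u^n_s}
=\ip{n^2L^*\Psi_{\phi_s}+\sqrt n\,\partial_{\sV\phi_s'}\Psi_{\phi_s}}{u^n_s}.
\end{equation}
By \eqref{eq:crude} and \eqref{eq:apriori}, the functions $s\mapsto\ip{\Psi_{\phi_s}}{u^n_s}$ are
bounded and equicontinuous. They differ from $\ip{E_{\phi_s}}{u^n_s}$ by $O(1/n)$. Apply the
Arzel\`a--Ascoli theorem for a countable $L^2$-dense set of $\phi$, and use \eqref{eq:Gram}. This
gives a subsequence along which $u^n_s\to u_s$ weakly in the frame $t-s$ for every $s$. The limit is
bounded and weakly continuous, and $u_0=f$. By Lemma~\ref{lem:H1} and Fatou's lemma,
$\int_0^S\fE(u_s)\,ds<\infty$.

Fix $\delta\in(0,1)$. We integrate \eqref{eq:ds} and insert \eqref{eq:evol}. The components
$\Pi_v\phi_s$ have disjoint supports unless $|t-s|=O(n^{-1/2})$. So the mixed terms in
$\Gamma(\phi_s,\phi_s)$ contribute $o(1)$. In the term $Q$ we average the second letter over
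$\lfloor\delta n\rfloor$ sites, at a cost $O(\sqrt\delta)$ by Lemma~\ref{lem:BG}. Put
\[
\kappa^{1,v}:=D\Pi_v\phi''-\Gamma(\Pi_v\phi,\Pi_v\phi)',\qquad
\kappa^{2,v}(x,y):=-\frac1\delta\,\mathbf 1_{\{0<y-x\le\delta\}}\,\Gamma^{\mathsf T}\Pi_v\phi'(x).
\]
With a constant in $O(\sqrt\delta)$ that is independent of $\delta$, we obtain
\[
\ip{E_{\phi_S}}{u^n_S}-\ip{E_{\phi_0}}{f_n}
=\sum_v\sum_{k=1}^2\int_0^S\ip{\cM_{\phi_s}I_k(\kappa^{k,v}_{v,s})}{u^n_s}\,ds+O(\sqrt\delta)+o(1).
\]
By Lemma~\ref{lem:avg} we may replace $\kappa^{k,v}$ by $\Pi_v^{\otimes k}\kappa^{k,v}$.

For a Riemann integrable kernel $\kappa$ with compact support and values in $\fq_v^{\otimes k}$, we have
\[
\ip{\cM_{\phi_s}I_k(\kappa_{v,s})}{u^n_s}\to\int_{\R^k}\ip\kappa{(u_s)^{(k)}_\phi}.
\]
For products of test functions, this follows by differentiating
$\ip{E_{\phi_s}}{u^n_s}\to\ip{\sE_\phi}{u_s}$ and using \eqref{eq:der}. The general case follows by
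approximation in $L^2$. By dominated convergence,
\begin{align*}
\ip{\sE_\phi}{u_S}-\ip{\sE_\phi}f
&=\int_0^S\!\!\int\ip{\bar D\phi''-\bar\Gamma(\phi,\phi)'}{(u_s)^{(1)}_\phi}\,dx\,ds\\
&\quad-\int_0^S\!\!\int\frac1\delta\int_0^\delta
\ip{\phi'(x)}{\bar\Gamma(u_s)^{(2)}_\phi(x,x+z)}\,dz\,dx\,ds+O(\sqrt\delta).
\end{align*}
Finally, $s\mapsto(u_s)^{(2)}_\phi$ lies in $L^2([0,S];H^1(\R^2))$. So the average over $z$ converges to
the trace on the diagonal as $\delta\to0$, and we obtain \eqref{eq:K}.\qed

\appendix

\section{Uniqueness for the Kolmogorov equation}\label{app:uniq}

The method of this appendix, a truncation of the chaos expansion, is due to \cite{GP20,GPP}.
We give the argument because $\bar D$ need not be symmetric.

\begin{lemma}\label{lem:uniq}
For each initial value, the Kolmogorov equation has at most one solution.
\end{lemma}

\begin{proof}
Let $u$ be a solution with initial value $0$. We may assume that it is real. In this proof $u_k$
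denotes its component in the $k$-th chaos, and $\|w\|_1^2=\|w\|^2+\fE(w)$. Define
\[
\mathfrak d(w,\tilde w):=\int\EE\ip{\bar D\,\partial_x\fD_xw}{\partial_x\fD_x\tilde w}\,dx,\qquad
\fb(w,\tilde w):=\int\EE\ip{\partial_x\fD_xw}{\bar\Gamma\,\fD_x\fD_x\tilde w}\,dx .
\]
For $F\in H^1(\R^2)$ with values in a Hilbert space, $\int|F(x,x)|^2dx\le2\|F\|\,\|\partial_1F\|$. If
$\tilde w$ lies in the chaos of order $k+1$, then $\|\fD^2\tilde w\|^2=k(k+1)\|\tilde w\|^2$ and
$\|\partial_1\fD^2\tilde w\|^2=k\,\fE(\tilde w)$. Hence, for $w$ in the $k$-th chaos,
\begin{equation}\label{eq:b}
|\fb(w,\tilde w)|\le C(k+1)^{3/4}\|w\|_1\|\tilde w\|_1 .
\end{equation}

We have $\fD_x\sE_\phi=\phi(x)\sE_\phi$. By the symmetry in Lemma~\ref{lem:flux}, the right side of
\eqref{eq:limitgen} equals $-\mathfrak d(\sE_\phi,u)+\fb(u,\sE_\phi)-\fb(\sE_\phi,u)$. Replace $\phi$ by
$z\phi$ in \eqref{eq:K} and compare powers of $z$. This gives
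\[
\frac d{dt}\ip w{u_k}=-\mathfrak d(w,u_k)+\fb(u_{k-1},w)-\fb(w,u_{k+1})
\]
when $w$ is the $k$-th component of $\sE_\phi$. By density and \eqref{eq:b}, it holds for all $w$ in the
$k$-th chaos with $\|w\|_1<\infty$. So $u_k$ is square integrable in time for the norm $\|\cdot\|_1$, and
its time derivative is square integrable for the dual norm. In this situation
$\frac d{dt}\|u_k\|^2=2\ip{u_k}{\partial_tu_k}$ \cite[Ch.~III, Lemma~1.2]{Te}.

Sum over $k\le m$. The terms with $\fb$ telescope, and $\mathfrak d(u_k,u_k)\ge0$. Therefore
\[
\frac12\sum_{k\le m}\|u_k(t)\|^2\le\int_0^t|\fb(u_m,u_{m+1})|\,ds\le C(m+1)^{3/4}(c_m+c_{m+1}),
\]
where $c_k=\int_0^t\|u_k\|_1^2\,ds$. Since $\sum_kc_k<\infty$, the right side tends to $0$ along a
subsequence of $m$. Thus $u=0$.
\end{proof}

\section{Proofs of Lemma~\ref{lem:flux} and Corollary~\ref{cor:SU}}\label{app:flux}

\begin{proof}[Proof of Lemma~\ref{lem:flux}]
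For $\sigma\in\fB$ let $\sg(\sigma)=\tr(G\sigma^{\otimes r})$. For small $\alpha,\beta\in\fq$ let
\begin{equation}\label{eq:cG}
\cG(\alpha,\beta):=\sg\Big(\frac{\varrho(1+\alpha)(1+\beta)}{1+\ip\alpha\beta}\Big),
\end{equation}
and let $\nabla_1\cG$ be the gradient in the first variable. Since $G$ is invariant,
$\sg(\sigma\sigma')=\sg(\sigma'\sigma)$. So $\cG$ is symmetric.

Put $\sigma=\varrho(1+\beta)$. We have $a^*(1+\beta)^{\otimes\Lambda}=(G-\tau G)(1+\beta)^{\otimes\Lambda}$. In
\eqref{eq:flux} we may replace $\alpha$ on the right by $\alpha_0=\alpha-\ip\alpha\beta$, which
satisfies $\tr(\sigma\alpha_0)=0$. This gives
\[
\ip\alpha{J(\beta)}=\tr\Big(\sigma^{\otimes\Lambda}(G-\tau G)\sum_{x\in\Lambda}x\,\alpha_0[x]\Big)
=-\sum_{x=0}^{r-1}\tr\big(\sigma^{\otimes r}G\,\alpha_0[x]\big).
\]
In other words,
\begin{equation}\label{eq:JG}
J(\beta)=-\nabla_1\cG(0,\beta).
\end{equation}
By the symmetry of $\cG$, the matrix $\sV$ is symmetric, and up to terms of order four,
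\begin{equation}\label{eq:Taylor}
\cG(\alpha,\beta)-\cG(\alpha,0)-\cG(0,\beta)+\cG(0,0)
=-\ip\alpha{\sV\beta}-\ip\beta{\Gamma(\alpha,\alpha)}-\ip\alpha{\Gamma(\beta,\beta)}.
\end{equation}

For $w\in\fq_\C$ expand $\sg(\varrho(1+w))=\sg_0+\sg_1(w)+\sg_2(w,w)+\sg_3(w,w,w)+\cdots$ in symmetric
multilinear forms. Extend $\sg_1$ to $\fB$ by $\sg_1(1)=0$. In \eqref{eq:cG} we have
$w=(\alpha+\beta+\alpha\circ\beta)/(1+\ip\alpha\beta)$, where $\alpha\circ\beta=\alpha\beta-\ip\alpha\beta$.
Comparison with \eqref{eq:Taylor} gives
\begin{align*}
-\omega(\alpha\,\sV\beta)&=\sg_1(\alpha\beta)+2\sg_2(\alpha,\beta),\\
-\ip\alpha{\Gamma(\beta,\beta)}&=-\ip\alpha\beta\,\sg_1(\beta)+2\sg_2(\alpha\circ\beta,\beta)+3\sg_3(\alpha,\beta,\beta).
\end{align*}
The first identity shows that $\sg_1$ is a trace on $\fB$. Let $\beta\in\fq_v$. Use the first identity
with $\alpha\circ\beta$ in place of $\alpha$, and substitute into the second. We get
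\begin{equation}\label{eq:Gamma}
\ip\alpha{\Gamma(\beta,\beta)}=(v\,\omega+\sg_1)(\alpha\beta^2)-3\sg_3(\alpha,\beta,\beta).
\end{equation}
This is the derivative in the direction $\alpha$ of the cubic form
$\frac13(v\omega+\sg_1)(\beta^3)-\sg_3(\beta,\beta,\beta)$, which proves the symmetry on $\fq_v$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:SU}]
The group algebra of the permutations of three sites is $\C\oplus\C\oplus M_2(\C)$, and it acts by
invariant operators. The element $T_{12}-T_{01}$ lies in the last summand and has eigenvalues
$\pm\sqrt3$ there. So it equals $[K,K^*]$, where $K$ is $3^{1/4}$ times an off-diagonal matrix unit in
its eigenbasis. Assumption~\ref{ass} then holds with $G=-T_{01}$.

Here $\varrho=1/d$, and $\sg(\sigma)=-\tr\sigma^2$ when $\tr\sigma=1$. Hence $\sg_1=\sg_3=0$ and
$\sg_2(w,w)=-\omega(w^2)/d$. This gives $\sV=2/d$, and \eqref{eq:Gamma} gives
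$\Gamma(\beta,\beta)=\frac2d(\beta^2-\frac1d\tr\beta^2)$. The latter vanishes identically only for $d=2$.
The construction of $D$ commutes with conjugation by $SU(d)$, which acts irreducibly on $\fq_\C$.
So $D$ is a scalar, and Theorem~\ref{thm:many} gives the result.
\end{proof}

\begin{thebibliography}{CGMO}

\bibitem[AD]{AD} D.~Ampelogiannis and B.~Doyon. Rigorous bound on hydrodynamic diffusion for
chaotic open spin chains. \emph{J. Stat. Phys.} 193 (2026), 92.

\bibitem[BFS]{BFS} C.~Bernardin, T.~Funaki and S.~Sethuraman. Derivation of coupled KPZ--Burgers
equation from multi-species zero-range processes. \emph{Ann. Appl. Probab.} 31 (2021).

\bibitem[BG]{BG} L.~Bertini and G.~Giacomin. Stochastic Burgers and KPZ equations from particle
systems. \emph{Comm. Math. Phys.} 183 (1997), 571--607.

\bibitem[CGMO]{CGMO} G.~Cannizzaro, P.~Gon\c calves, R.~Misturini and A.~Occelli. From ABC to KPZ.
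\emph{Probab. Theory Related Fields} 191 (2025).

\bibitem[DT]{DT} A.~Dembo and L.-C.~Tsai. Weakly asymmetric non-simple exclusion process and the
Kardar--Parisi--Zhang equation. \emph{Comm. Math. Phys.} 341 (2016).

\bibitem[G\"a]{Ga} J.~G\"artner. Convergence towards Burgers' equation and propagation of chaos for
weakly asymmetric exclusion processes. \emph{Stochastic Process. Appl.} 27 (1988).

\bibitem[GJ]{GJ} P.~Gon\c calves and M.~Jara. Nonlinear fluctuations of weakly asymmetric
interacting particle systems. \emph{Arch. Ration. Mech. Anal.} 212 (2014).

\bibitem[GJS]{GJS} P.~Gon\c calves, M.~Jara and M.~Simon. Second order Boltzmann--Gibbs principle
for polynomial functions and applications. \emph{J. Stat. Phys.} 166 (2017).

\bibitem[GPP]{GPP} L.~Gr\"afner, N.~Perkowski and S.~Popat. Energy solutions of singular SPDEs on
Hilbert spaces with applications to domains with boundary conditions. Preprint, 2024.

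\bibitem[GP18]{GP18} M.~Gubinelli and N.~Perkowski. Energy solutions of KPZ are unique.
\emph{J. Amer. Math. Soc.} 31 (2018).

\bibitem[GP20]{GP20} M.~Gubinelli and N.~Perkowski. The infinitesimal generator of the stochastic
Burgers equation. \emph{Probab. Theory Related Fields} 178 (2020).

\bibitem[JKB]{JKB} T.~Jin, A.~Krajenbrink and D.~Bernard. From stochastic spin chains to quantum
Kardar--Parisi--Zhang dynamics. \emph{Phys. Rev. Lett.} 125 (2020). arXiv:2001.04278.

\bibitem[Ko]{Ko} K.~Komoriya. Hydrodynamic limit for asymmetric mean zero exclusion processes with
speed change. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 34 (1998).

\bibitem[KS]{KS} K.~Kuwae and T.~Shioya. Convergence of spectral structures: a functional analytic
theory and its applications to spectral geometry. \emph{Comm. Anal. Geom.} 11 (2003).

\bibitem[LLL+]{Liu} Y.~Liu, D.~Li, K.~Lu, M.~Xu and L.~Pan. Kardar--Parisi--Zhang density
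hydrodynamics in a coherent XXZ--ASEP Lindbladian. arXiv:2611.06369.

\bibitem[LP]{LP} R.~Lyons and Y.~Peres. \emph{Probability on Trees and Networks}. Cambridge
University Press, 2016.

\bibitem[NVZ]{NVZ} B.~Nachtergaele, A.~Vershynina and V.~A.~Zagrebnov. Lieb--Robinson bounds and
existence of the thermodynamic limit for a class of irreversible quantum dynamics.
\emph{Contemp. Math.} 552 (2011).

\bibitem[Qu]{Qu} J.~Quastel. Diffusion of color in the simple exclusion process.
\emph{Comm. Pure Appl. Math.} 45 (1992).

\bibitem[So]{So} P.~M.~Soardi. Rough isometries and Dirichlet finite harmonic functions on graphs.
\emph{Proc. Amer. Math. Soc.} 119 (1993).

\bibitem[Sp]{Sp} H.~Spohn. Nonlinear fluctuating hydrodynamics for anharmonic chains.
\emph{J. Stat. Phys.} 154 (2014).

\bibitem[Sup]{Sup} \emph{Superdiffusive transport in coherent asymmetric exclusion}. Preprint,
arXiv:2612.50155.

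\bibitem[Te]{Te} R.~Temam. \emph{Navier--Stokes Equations: Theory and Numerical Analysis}.
North-Holland, 1977.

\bibitem[TWV]{TWV} K.~Temme, M.~M.~Wolf and F.~Verstraete. Stochastic exclusion processes versus
coherent transport. \emph{New J. Phys.} 14 (2012). arXiv:0912.0858.

\bibitem[Va]{Va} S.~R.~S.~Varadhan. Nonlinear diffusion limit for a system with nearest neighbor
interactions II. In \emph{Asymptotic Problems in Probability Theory: Stochastic Models and
Diffusions on Fractals}, Pitman Res. Notes Math. Ser. 283, 1993.

\end{thebibliography}

\end{document}
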